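# Standard modules and the poles of intertwining operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a quasi-split group over a non-archimedean local field of any characteristic. We show that the length of the Jantzen filtration of a generic standard module equals the order of the pole of its local coefficient. The case of order zero is the standard module conjecture. We also prove, for every such $G$, the holomorphy conjecture of Casselman and Shahidi: the poles of the standard intertwining operator are those of a product of $L$-functions, with the same orders.

&nbsp;

Throughout, $F$ is a non-archimedean local field of arbitrary characteristic, $q$ is the order of its residue field, and $G$ is the group of $F$-points of a connected reductive $F$-group. We fix a minimal parabolic subgroup. For a standard parabolic subgroup $P=MU$, the symbols $T_M$, $a_M$, $a_M^{*+}$, $H_M$, $\Sigma(P)$, $\overline P$ and $i_P^G$ have the same meaning as in [HM]. In particular $\pi_\nu=q^{-\langle\nu,H_M(\cdot)\rangle}\pi$. When $G$ is quasi-split, $\psi$ is a non-degenerate character compatible with the chosen Weyl group representatives [Sh2, §3].

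Let $\tau$ be an irreducible tempered representation of $M$, let $\nu\in a_M^{*+}$, and put $I=i_P^G\tau_\nu$. Call $\xi\in a_M^*$ *regular* if it is orthogonal to no root in $\Sigma(P)$, and fix such a $\xi$. Let $I^k$ be the set of values $v(0)$ of the polynomials $v(t)$, with coefficients in the space of $I$, such that
$$J_{\overline P|P}(\tau_{\nu+t\xi})\,v(t)\equiv0 \pmod{t^k}.$$
The subrepresentations $I=I^0\supseteq I^1\supseteq\cdots$ form the *Jantzen filtration*, and $I/I^1$ is the Langlands quotient.

For generic $\tau$, the standard module conjecture of [CSh] says that $I^1=0$ if and only if the local coefficient $C_\psi(\cdot,\tau)$ is regular at $\nu$. Heiermann and Muić [HM] deduced it from the tempered $L$-function conjecture. The latter was proved by Heiermann and Opdam [HO], and del Castillo, Henniart and Lomelí [dCHL] extended both results to positive characteristic. We prove the following for quasi-split $G$ and $\psi$-generic $\tau$.

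> **A.** *If $C_\psi(\nu+t\xi,\tau)$ has a pole of order $d\ge0$ at $t=0$, then $I^{d+1}=0$ and $I^d$ contains the generic constituent of $I$.*

> **B.** *If $P$ is maximal, then $\prod_iL(is,\tau,r_i)^{-1}\,J_{\overline P|P}(\tau_{s\tilde\alpha})$ is holomorphic and non-zero at every $s\in\mathbb C$.*

The holomorphy in **B** is conjectured in [CSh, p. 563]. Luo [Luo] proved **B** for groups of classical type in characteristic $0$ and left the exceptional groups open. Our proof treats all types at once.

The vanishing in **A** and the holomorphy in **B** remain true when only the cuspidal support of $\tau$ is generic (**4.2**, **4.3**). For arbitrary $G$ and $\tau$ we bound the length of the filtration by the codimension of a nilpotent orbit (**3.4**). That last bound is conditional: it needs the Hecke algebra of the cuspidal support to be of geometric type, which we do not prove in general.

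The proof applies Lusztig's strong induction theorem [Lu3] to two opposite parabolic subgroups of a complex group and compares the resulting modules through an Euler class. We return to $G$ by Solleveld's equivalence of categories [So1]. Solleveld used this reduction in [So2] to prove the generalized injectivity conjecture. The use of Whittaker functionals for the non-vanishing in **B** follows [Luo].

The closest work on the Hecke algebra side is Ciubotaru's proof [Ci] of the Jantzen conjecture for graded Hecke algebras with equal parameters, which builds on an unpublished note of Grojnowski (see also [Dr] for $GL_n$). For those algebras and for dominant rational directions, our bound on the length can also be read off from his multiplicity formula. Our argument is independent of his, and it allows every regular direction and every cuspidal local system. Intertwining operators normalized by $L$-functions have also been studied on the stack of Langlands parameters by Chen [Ch].

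&nbsp;

**1.** We begin with the facts about intertwining operators and local coefficients that will be needed.

**1.1** Put $\mathcal O=\mathbb C[[t]]$ and $\mathcal K=\mathbb C((t))$. Fix any $\nu\in a_M^*$ and a regular $\xi\in a_M^*$. For a representation $\pi$ of $M$ of finite length, let $\pi_t$ be $\pi\otimes\mathcal O$ twisted by $q^{-\langle\nu+t\xi,H_M(\cdot)\rangle}$, and put
$$I(\pi)=i_P^G\pi_t,\qquad \overline I(\pi)=i_{\overline P}^G\pi_t .$$
Their invariants under a compact open subgroup are free $\mathcal O$-modules of finite rank.

Let $\tau$ be irreducible and tempered. The standard intertwining operators are rational [W, IV.1]. Their Laurent expansions give a map $J:I(\tau)\otimes\mathcal K\to\overline I(\tau)\otimes\mathcal K$ and a map $\overline J$ in the other direction. We have $\overline JJ=\mu^{-1}$, where $\mu=\mu(\tau_{\nu+t\xi})$ is Harish-Chandra's function up to a constant.

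Let $n$ be the least integer with $t^nJ\,I(\tau)\subseteq\overline I(\tau)$. Define $\bar n$ likewise for $\overline J$, let $m$ be the valuation of $\mu$, and put
$$\ell(\tau,\nu,\xi)=n+\bar n-m .$$
If $\nu\in a_M^{*+}$, then $J$ is regular and non-zero at $t=0$. In that case $n=0$, and $\ell$ is the order of the pole of $J^{-1}=\mu\overline J$.

**1.2 Lemma:** *Let $\pi$ be a finite direct sum of irreducible tempered representations, one of which is $\tau$. Suppose that there are $\mathcal O[G]$-linear maps $a:I(\pi)\to\overline I(\pi)$ and $b:\overline I(\pi)\to I(\pi)$ such that $ba$ is a scalar of valuation $d$. Then $\ell(\tau,\nu,\xi)\le d$.*

*Proof:* Let $\tau',\tau''$ be irreducible summands of $\pi$, and work over $\mathcal K$. A map $I(\tau')\to\overline I(\tau'')$ is the same as a map from the Jacquet module $r_{\overline P}I(\tau')$ to $\tau''_t$.

Filter this Jacquet module by the geometric lemma. On the term indexed by a Weyl group element $w$, the exponents of $T_M$ depend on $t$ through the orthogonal projection of $w\xi$ to $a_M^*$. This projection equals $\xi$ only if $w\xi=\xi$. As $\xi$ is regular, $w$ then lies in the Weyl group of $M$, and the corresponding term is $\tau'_t$. So the space of maps is zero if $\tau'\not\simeq\tau''$, and is the line $\mathcal KJ$ if $\tau'=\tau''$. The same holds with $P$ and $\overline P$ exchanged.

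Hence $a$ and $b$ respect the isotypic components of $\pi$. On the component of $\tau$ they have the form $A\otimes J$ and $B\otimes\overline J$, with square matrices $A,B$ over $\mathcal K$. The entries of $A$ have valuation $\ge n$, and those of $B$ have valuation $\ge\bar n$. Since $BA$ is a scalar of valuation $d+m$, we get $n+\bar n\le d+m$. $\square$

**1.3** Let $P_0\subseteq P$ be a standard parabolic subgroup with Levi factor $M_0$, and let $\sigma$ be an irreducible unitary cuspidal representation of $M_0$. Write $a_0=a_{M_0}$, and view its elements as linear forms on $a_0^*$. Each $\eta\in\Sigma(P_0)$ gives a Levi subgroup $M_\eta$ in which $M_0$ is maximal, and a function $\mu_\eta$. By results of Harish-Chandra and Silberger [Si1], [Si2, 3.5], there are two cases.

- If $\mu_\eta(\sigma)\ne0$, the intertwining operators attached to $\eta$ are regular and invertible at $\sigma_\lambda$ for all $\lambda\in a_0^*$.
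- If $\mu_\eta(\sigma)=0$, the reflection in $\eta$ is induced by an element of $M_\eta$ that fixes $\sigma$. There is a unique positive multiple $\beta\in a_0$ of $\eta^\vee$ such that $\mu_\eta(\sigma_\lambda)$ equals $\beta(\lambda)^2/(1-\beta(\lambda)^2)$ times an analytic function without zeros on $a_0^*$. The representation of $M_\eta$ induced from $\sigma_\lambda$ is reducible exactly when $\beta(\lambda)=\pm1$.

Let $\Phi^+$ be the set of these $\beta$, and put $\Phi=\Phi^+\cup-\Phi^+$. The set $\Phi$ is stable under the group $W(\Phi)$ generated by its reflections, and it becomes a reduced root system after its elements are rescaled. So we may speak of its simple roots. Let $\Phi_M$ be the part of $\Phi$ that comes from $M$.

Write $\doteq$ for equality up to a unit of $\mathcal O$. Suppose that $\tau$ is a subquotient of $i^M_{P_0\cap M}\sigma_\lambda$, and put $x_t=\lambda+\nu+t\xi$. The product formula for intertwining operators gives
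$$\mu(\tau_{\nu+t\xi})\doteq\prod_{\beta\in\Phi^+-\Phi_M}\frac{\beta(x_t)^2}{1-\beta(x_t)^2}.\tag{1}$$

**1.4** Now let $G$ be quasi-split and $\tau$ be $\psi$-generic. We refer to [Sh1], [Sh2] for what follows, and to [Lo], [dCHL] in positive characteristic.

There are Whittaker functionals $\Omega$ on $i_P^G\tau_\nu$ and $\overline\Omega$ on $i^G_{\overline P}\tau_\nu$, holomorphic in $\nu$ and non-zero for every $\nu$, such that
$$\Omega=C_\psi(\nu,\tau)\ \overline\Omega\circ J_{\overline P|P}(\tau_\nu).\tag{2}$$
If $P$ is maximal, let $\tilde\alpha\in a_M^{*+}$ be Shahidi's fundamental weight. Up to monomials in $q^{-s}$,
$$C_\psi(s\tilde\alpha,\tau)=\prod_i\gamma(is,\tau,r_i),\qquad \gamma(s,\tau,r_i)=\frac{L(1-s,\tau^\vee,r_i)}{L(s,\tau,r_i)} .$$
(We use these formulas to fix the choice between $r_i$ and its contragredient.) The $L$-functions are inverses of polynomials in $q^{-s}$. By [HO] and [dCHL] they have no pole for $\Re(s)>0$, so $\gamma(s,\tau,r_i)$ has no zero there.

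Suppose that $\sigma$ is generic. If $\eta$ contributes an element $\beta$ to $\Phi^+$, then exactly one of the $\gamma$-factors of $\sigma_\lambda$ in $M_\eta$ has real zeros or poles. They are those of $(s+\beta(\lambda))/(1-s-\beta(\lambda))$. The other $\gamma$-factors, for any $\eta$, have none [Sh2, §§7–8]. Multiplicativity therefore gives
$$C_\psi(\nu+t\xi,\tau)\doteq\prod_{\beta\in\Phi^+-\Phi_M}\frac{\beta(x_t)}{1-\beta(x_t)}.\tag{3}$$
For maximal $P$ it also shows that $\gamma(s,\tau,r_i)$ has the same real zeros and poles as
$$\prod_{\beta\in\Phi^+-\Phi_M,\ \beta(\tilde\alpha)=i}\frac{s+\beta(\lambda)}{1-s-\beta(\lambda)}.\tag{4}$$

The next lemma is essentially known; see [HO] and [So2]. We include a proof that needs no case distinction.

**1.5 Lemma:** *If $G$ is quasi-split and $\sigma$ is generic, then $\Phi$ is a reduced root system, without any rescaling.*

*Proof:* Let $\beta_1,\beta_2$ be simple roots with $\langle\beta_1,\beta_2^\vee\rangle=-k<0$. Replace $G$ by the Levi subgroup whose roots relative to $M_0$ are those in the plane of $\beta_1,\beta_2$. Let $M$ be the Levi subgroup attached to $\beta_2$, and choose $P$ so that $\beta_1(\tilde\alpha)>0$. After a conjugation, $P$ is standard.

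Put $\lambda=\beta_2^\vee/2$. The representation of $M$ induced from $\sigma_\lambda$ is reducible, and its generic constituent $\tau$ is square integrable [Sh2, 8.1].

Consider (4) with $i=\beta_1(\tilde\alpha)$. The factor of $\beta_1$ vanishes at $s=k/2>0$, but $\gamma(s,\tau,r_i)$ does not. So some $\beta\in\Phi$ satisfies
$$\beta(\tilde\alpha)=\beta_1(\tilde\alpha),\qquad \beta(\lambda)=1-k/2=\beta_1(\lambda)+\beta_2(\lambda).$$
As $\beta_2(\tilde\alpha)=0$, this says that $\beta=\beta_1+\beta_2$.

Now $\beta$ is conjugate to $\beta_1$ or $\beta_2$, so it has the same length as one of them. Hence one of the numbers $\langle\beta_1,\beta_2^\vee\rangle$, $\langle\beta_2,\beta_1^\vee\rangle$ equals $-1$. Their product is $1$, $2$ or $3$, because $W(\Phi)$ is a Weyl group. Thus all Cartan numbers of the simple roots are integers. $\square$

&nbsp;

**2.** This section concerns complex groups only.

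**2.1** We use the setting of [Lu3, §1]. Let $\mathcal G$ be a complex connected reductive group with Lie algebra $\mathfrak g$, equipped with a cuspidal datum. The datum provides a vector space $\mathfrak h$, a Weyl group $W$, simple roots $\alpha_i$, integers $c_i\ge2$, and a map $\dot{\mathfrak g}\to\mathfrak g$ with a local system $\dot{\mathcal L}$ on $\dot{\mathfrak g}$.

Lusztig's algebra $\mathbf H$ is generated by $W$ and $\mathbf S=\operatorname{Sym}(\mathfrak h^*)[\mathbf r]$, with $\mathbf r$ central and
$$s_i\,p-s_i(p)\,s_i=c_i\mathbf r\,\frac{p-s_i(p)}{\alpha_i}\qquad(p\in\mathbf S).$$
In the *principal case*, $\mathfrak h$ is a Cartan subalgebra, $\dot{\mathfrak g}$ is Grothendieck's simultaneous resolution, $\dot{\mathcal L}$ is constant, and all $c_i$ equal $2$. Only this case is needed for **A** and **B**.

The group $\mathcal G\times\mathbb C^\times$ acts on $\mathfrak g$ by $(g,z)X=z^{-2}\operatorname{Ad}(g)X$. Let $\mathcal C$ be a subtorus and $Y\subseteq\mathfrak g$ a $\mathcal C$-stable subvariety, with preimage $\dot Y$ in $\dot{\mathfrak g}$. We write $\mathcal H(Y)=H_*^{\mathcal C}(\dot Y,\dot{\mathcal L})$ for equivariant Borel–Moore homology. It is a module over the ring $H^*_{\mathcal C}$ of polynomials on $\operatorname{Lie}\mathcal C$. It carries $H^*_{\mathcal C}$-linear actions of $W$ and $\mathbf S$, which commute with direct image under closed embeddings $Y\subseteq Y'$.

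**2.2** Let $\mathcal Q$ be a parabolic subgroup that contains one of the parabolic subgroups of the cuspidal datum. Let $\mathcal G'$ be a Levi factor and $\overline{\mathcal Q}$ the opposite parabolic subgroup. Denote the two nilradicals by $\mathfrak n$ and $\overline{\mathfrak n}$. The choice of $\mathcal Q$ embeds the algebra $\mathbf H'$ of $\mathcal G'$ in $\mathbf H$. For an $\mathbf H'$-module $V$ put
$$\operatorname{ind}V=\mathbf H\otimes_{\mathbf H'}V,\qquad\operatorname{coind}V=\operatorname{Hom}_{\mathbf H'}(\mathbf H,V).$$

Let $(y,h,f)$ be an $\mathfrak{sl}_2$-triple in $\operatorname{Lie}\mathcal G'$, and let $\mathcal C$ be a maximal torus of
$$\{(g,z)\in\mathcal G'\times\mathbb C^\times:\ \operatorname{Ad}(g)y=z^2y,\ \operatorname{Ad}(g)f=z^{-2}f\}.$$
Put $E=\mathcal H(\{y\})$, and let $V$ be the same space formed in $\mathcal G'$. Write $\mathfrak n^f$ for the centralizer of $f$ in $\mathfrak n$, and define $\varepsilon,\bar\varepsilon\in H^*_{\mathcal C}$ by
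$$\varepsilon(x,r)=\det(\operatorname{ad}x-2r\mid\mathfrak n^f),\qquad \bar\varepsilon(x,r)=\det(\operatorname{ad}x-2r\mid\overline{\mathfrak n}^f).$$
Both are non-zero at $(h,1)$. We use four results of Lusztig. All isomorphisms in them are linear over $\mathbf H$ and $H^*_{\mathcal C}$.

(a) $E$ is an $\mathbf H$-module on which $\mathbf r$ acts as the function $r$, and it is projective over $H^*_{\mathcal C}$ ([Lu1, 7.2, 8.6, 8.13], [Lu3, 1.12–1.13]).

(b) After inverting $\varepsilon$, the modules $\operatorname{ind}V$ and $E$ are isomorphic [Lu3, 1.17].

(c) $\mathcal H(y+\mathfrak n^f)$ is an $\mathbf H$-module isomorphic to $\operatorname{ind}V$. This is the strong induction theorem [Lu3, 2.16].

(d) Let $\mathcal G$ be semisimple. Call a finite-dimensional $\mathbf H/(\mathbf r+\frac12)$-module *square integrable* if the real part of each of its weights is negative on every non-zero dominant element of $\mathfrak h^*_{\mathbb R}$. Every simple square integrable module is a direct summand of the specialization of $\mathcal H(\{y\})$ at $(-h/2,-1/2)$, for some distinguished $y$. This whole specialization is square integrable [Lu3, 1.15, 1.22]. In the principal case its weights are conjugate to $-h/2$.

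The following form of second adjointness is standard.

**2.3 Lemma:** *The module induced from $V$ through the embedding of $\mathbf H'$ defined by $\overline{\mathcal Q}$ is isomorphic to $\operatorname{coind}V$.*

*Proof:* Let $W'$ be the Weyl group of $\mathbf H'$. Let $w_0,w_0'$ be the longest elements of $W,W'$, and put $w=w_0w_0'$ and $W''=wW'w^{-1}$.

The two parabolic subgroups induce the same cuspidal datum on $\mathcal G'$ [Lu3, 1.2–1.3]. Replacing $\mathfrak n$ by $\overline{\mathfrak n}$ replaces the positive roots by their images under $w^{-1}$. So the embedding $\phi$ defined by $\overline{\mathcal Q}$ is given by $\phi(p)=w(p)$ for $p\in\mathbf S$ and $\phi(u)=wuw^{-1}$ for $u\in W'$.

The coset $W'w^{-1}=w^{-1}W''=W'w_0$ has minimal element $w^{-1}$, and its complement is a lower set for the Bruhat order. For $u\in W$ and $p\in\mathbf S$ we have $u\,p\in u(p)\,u+\sum_{u'<u}\mathbf Su'$. It follows that
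$$\mathbf N=\bigoplus_{u\notin W'w^{-1}}\mathbf Su$$
is an $(\mathbf H',\phi(\mathbf H'))$-bimodule, and that $w^{-1}\phi(z)\equiv zw^{-1}\pmod{\mathbf N}$ for $z\in\mathbf H'$.

Define $\Lambda:\mathbf H\to\mathbf H'$ by $\Lambda(\mathbf N)=0$ and $\Lambda(zw^{-1})=z$. Then $\Lambda(z_1z\,\phi(z_2))=z_1\Lambda(z)z_2$ for $z_1,z_2\in\mathbf H'$ and $z\in\mathbf H$. We obtain an $\mathbf H$-linear map
$$\mathbf H\otimes_{\phi(\mathbf H')}V\to\operatorname{coind}V,\qquad z\otimes v\mapsto\big(z'\mapsto\Lambda(z'z)v\big).$$
The two sides are sums of copies of $V$, indexed by $W/W''$ and $W'\backslash W$. For $u,u'\in W$, the element $\Lambda(u'u)$ lies in $W'$ if $u'u\in W'w^{-1}$ and is zero otherwise. So the matrix of our map has exactly one non-zero entry in each row and column, and that entry is invertible. $\square$

**2.4 Proposition:** *There are maps $a:\operatorname{ind}V\to\operatorname{coind}V$ and $b:\operatorname{coind}V\to\operatorname{ind}V$, linear over $\mathbf H$ and $H^*_{\mathcal C}$, such that $ba=\varepsilon\bar\varepsilon$.*

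*Proof:* Put $\mathcal A=y+\mathfrak n^f$. The inclusion of $y$ gives an $\mathbf H$-linear map $j$, which is part of the localization sequence
$$\mathcal H(\mathcal A-\{y\})\to E\xrightarrow{\ j\ }\mathcal H(\mathcal A)\to\mathcal H(\mathcal A-\{y\}).$$

Up to sign, $\varepsilon$ is the equivariant Euler class of the $\mathcal C$-module $\mathfrak n^f$. On $\mathcal A-\{y\}$ the constant bundle with fibre $\mathfrak n^f$ has the equivariant section $X\mapsto X-y$, which vanishes nowhere. So $\varepsilon$ maps to zero in $H^*_{\mathcal C}(\mathcal A-\{y\})$. The action of $H^*_{\mathcal C}$ on $\mathcal H(\mathcal A-\{y\})$ factors through this ring. Therefore $\varepsilon$ kills the kernel and the cokernel of $j$.

By (a), $j$ is injective. Hence there is a unique map $p:\mathcal H(\mathcal A)\to E$ with $jp=\varepsilon$. It is linear over $\mathbf H$ and $H_{\mathcal C}^*$, and it satisfies $pj=\varepsilon$.

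In the same way, $\overline{\mathcal A}=y+\overline{\mathfrak n}^f$ gives maps $\bar j$ and $\bar p$ whose composites are $\bar\varepsilon$. By (c), $\mathcal H(\mathcal A)\simeq\operatorname{ind}V$. By (c) for $\overline{\mathcal Q}$ together with **2.3**, $\mathcal H(\overline{\mathcal A})\simeq\operatorname{coind}V$. Take $a=\bar jp$ and $b=j\bar p$. $\square$

&nbsp;

**3.** We return to $G$, which need not be quasi-split in this section. The pair $(M_0,\sigma)$ is as in **1.3**.

**3.1** For a standard Levi subgroup $M\supseteq M_0$, let $\mathbb H_M$ be the algebra generated by $S=\operatorname{Sym}(a_0\otimes\mathbb C)$ and $W(\Phi_M)$, with the relations
$$s_\beta\,p-s_\beta(p)\,s_\beta=\frac{p-s_\beta(p)}{\beta}\qquad(p\in S,\ \beta\text{ simple}).$$
Let $R_M$ be the finite group of elements of $N_M(M_0)/M_0$ that fix $\sigma$ and $\Phi_M^+$. Let $\mathcal R(M)$ be the category of representations of $M$ of finite length whose irreducible subquotients have cuspidal support of the form $(M_0,\sigma_\lambda)$ with $\lambda\in a_0^*$.

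Solleveld's theorem [So1, Theorem B] provides twisted crossed products $\widetilde{\mathbb H}_M=\mathbb H_M\rtimes\mathbb C[R_M,\natural]$ and equivalences
$$\mathcal F_M:\ \mathcal R(M)\to\{\text{finite-dimensional }\widetilde{\mathbb H}_M\text{-modules with all $S$-weights in }a_0^*\}.$$
They turn induction from standard parabolic subgroups into induction of modules. The functor $\mathcal F_{M_0}$ is the obvious one: it sends the twist of $\sigma$ by a finite-dimensional unramified representation to the $S$-module obtained by taking logarithms, so that $\sigma_\lambda\mapsto\mathbb C_\lambda$.

We have passed from right to left modules by the anti-automorphism that fixes $S$ and inverts group elements. We have also absorbed the parameters of [So1] into the roots. The result is $\Phi$, as one sees by comparing reducibility points in rank one.

Three consequences will be used.

(i) *$\mathcal F$ turns $i_{\overline P}^G$ into $\operatorname{Hom}_{\widetilde{\mathbb H}_M}(\widetilde{\mathbb H}_G,\cdot)$.* By Bernstein's second adjointness, the right adjoint of $i_P^G$ is the $\mathcal R(M)$-component of $r_{\overline P}$. Its own right adjoint is $i_{\overline P}^G$. For modules, the corresponding adjoints are restriction and coinduction.

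(ii) *For irreducible $\delta\in\mathcal R(M)$, an element $\lambda$ is a weight of $\mathcal F_M(\delta)$ if and only if $\delta$ is a quotient of $i^M_{P_0\cap M}\sigma_\lambda$.* This is Frobenius reciprocity for modules.

(iii) *The action of $z\in T_M$ corresponds to that of $\omega_\sigma(z)q^{-H_M(z)}$*, where $\omega_\sigma$ is the central character of $\sigma$ and $H_M(z)\in a_M$ is viewed as a central element of $\widetilde{\mathbb H}_M$. This is clear for modules induced from $S$, and every module is a quotient of such a one.

The next lemma is contained in [So1, Theorem C] for a particular choice of $P_0$. We need it for any choice. Let $a_0^M$ be the orthogonal complement of $a_M$ in $a_0$.

**3.2 Lemma:** *An irreducible $\delta\in\mathcal R(M)$ is essentially square integrable if and only if every weight of $\mathcal F_M(\delta)$ is negative on every non-zero $\Phi_M^+$-dominant element of $a_0^M$.*

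*Proof:* By Casselman's criterion and second adjointness, $\delta$ is essentially square integrable if and only if the following holds. Whenever $P'$ is a parabolic subgroup of $M$ with Levi factor $M_0$ and $\delta$ is a quotient of $i_{P'}^M\sigma_\lambda$, the form $\lambda$ is negative on the non-zero elements of the closed chamber of $P'$ in $a_0^M$.

Since $W(\Phi_M)$ fixes $\sigma$, it is enough to consider those $P'$ that define the positive system $\Phi_M^+$. For them $i_{P'}^M\sigma_\lambda\simeq i_{P_0\cap M}^M\sigma_\lambda$, by the first case of **1.3**. So by (ii) the $\lambda$ that occur are the weights of $\mathcal F_M(\delta)$. The union of the closed chambers of these $P'$ is the $\Phi_M^+$-dominant cone. $\square$

**3.3** We say that $\sigma$ is *of geometric type* if there are a group $\mathcal G$ with a cuspidal datum and an isomorphism $\mathfrak h\simeq a_0^*\otimes\mathbb C$ that takes $W$ to $W(\Phi)$ and the $2\alpha_i/c_i$ to the simple roots of $\Phi$. Then $s_i\mapsto-s_i$ identifies $\mathbf H/(\mathbf r+\frac12)$ with $\mathbb H_G$. Each standard $M\supseteq M_0$ corresponds to a standard Levi subgroup $\mathcal G_M$, and $a_M^*$ is central in its Lie algebra.

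By **1.5**, a generic $\sigma$ is of geometric type, with the principal cuspidal datum. In general the property follows from Lusztig's conjecture on the parameters of Hecke algebras (see the introduction of [So2]). That conjecture is known for most simple groups [So3].

Let $\tau$ be an irreducible tempered representation of $M$, and let $\nu\in a_M^*$. Choose standard Levi subgroups $M_0\subseteq M_1\subseteq M$, a unitary cuspidal $\sigma$ and a square integrable $\delta\in\mathcal R(M_1)$ such that $\tau$ is a summand of the representation induced from $\delta$. Assume that $\sigma$ is of geometric type.

By **3.2**, the $\Phi^+_{M_1}$-dominant cone in $a_0^{M_1}$ contains no line, so $\Phi_{M_1}$ spans $a_0^{M_1}$. Therefore $\mathbb H_{M_1}$ is the tensor product of $\operatorname{Sym}(a_{M_1}\otimes\mathbb C)$ with the algebra of the derived group of $\mathcal G_{M_1}$.

Choose a simple $\mathbb H_{M_1}$-submodule of $\mathcal F_{M_1}(\delta_\nu)$. The first factor acts on it through $\nu$. For the second factor it is square integrable, by **3.2**. So **2.2**(d) gives a triple $(y,h,f)$, with $y$ distinguished in $\operatorname{Lie}\mathcal G_{M_1}$, and a square integrable module $E_1$ of which our submodule is a summand. Put $x=-h/2+\nu$ and
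$$d(\tau,\nu)=\dim\{X\in\mathfrak g^f:\ [x,X]=-X\}.$$
Since $\mathfrak g=[y,\mathfrak g]\oplus\mathfrak g^f$, this is the codimension of the $Z_{\mathcal G}(x)$-orbit of $y$ in $\{X\in\mathfrak g:[x,X]=-X\}$.

**3.4 Theorem:** *Let $\tau$ be an irreducible tempered representation of $M$ whose cuspidal support is of geometric type. For every $\nu\in a_M^*$ and every regular $\xi$,*
$$\ell(\tau,\nu,\xi)\le d(\tau,\nu).$$
*If $\nu\in a_M^{*+}$ and $d=d(\tau,\nu)$, then $t^dJ^{-1}$ is regular at $t=0$ and $I^{d+1}=0$.*

*Proof:* Let $\mathcal C$ be the torus generated by the connected centre of $\mathcal G_{M_1}$ and the one-parameter subgroup tangent to $(h,1)$. As $y$ is distinguished in $\operatorname{Lie}\mathcal G_{M_1}$, this torus satisfies the requirement of **2.2** both for $\mathcal G_{M_1}$ and for $\mathcal G_M$. Evaluation at $(x+t\xi,-\frac12)$ gives a homomorphism $H^*_{\mathcal C}\to\mathcal O$. Let $V_1$ and $V$ be the base changes to $\mathcal O$ of $\mathcal H(\{y\})$, formed in $\mathcal G_{M_1}$ and in $\mathcal G_M$ respectively.

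*Step 1: the modules.* The connected centre of $\mathcal G_{M_1}$ acts trivially on the fibre over $y$ formed in that group. So $V_1=E_1\otimes\mathcal O$, with $H\in a_{M_1}$ acting by $\langle\nu+t\xi,H\rangle$.

The elements $\nu$ and $\xi$ are central in $\operatorname{Lie}\mathcal G_M$, and $\operatorname{ad}(-h/2)$ has non-negative eigenvalues on $\mathfrak g^f$. Hence the function $\varepsilon$ of the pair $\mathcal G_{M_1}\subseteq\mathcal G_M$ maps to a non-zero constant. By **2.2**(b),
$$V\simeq\mathbb H_M\otimes_{\mathbb H_{M_1}}V_1 .$$

Now apply **2.2** with $\mathcal G'=\mathcal G_M$ and $\mathcal Q$ standard. The image of $\varepsilon\bar\varepsilon$ in $\mathcal O$ is the determinant of $\operatorname{ad}(x+t\xi)+1$ on $\mathfrak n^f\oplus\overline{\mathfrak n}^f$. The element $\operatorname{ad}\xi$ is invertible on this space, because $\xi$ is regular. On the remaining part of $\mathfrak g^f$, the eigenvalues of $\operatorname{ad}x$ are non-negative. So the image of $\varepsilon\bar\varepsilon$ has valuation $d(\tau,\nu)$.

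*Step 2: the corresponding representations.* For $N\ge1$ let $\rho_N\in\mathcal R(M_1)$ correspond to $\widetilde{\mathbb H}_{M_1}\otimes_{\mathbb H_{M_1}}V_1/t^N$. It carries an action of $\mathcal O/t^N$, for which it is free, and $\rho_{N+1}/t^N=\rho_N$. The group $R_{M_1}$ preserves $\Phi_{M_1}^+$, so by **3.2** all irreducible subquotients of $\rho_N$ are essentially square integrable.

Twist $\rho_N$ by the inverse of $q^{-\langle\nu+t\xi,H_{M_1}(\cdot)\rangle}$. By (iii), $T_{M_1}$ acts on the result through the unitary character $\omega_\sigma$. By Casselman's criterion the result is square integrable, hence unitarizable, hence semisimple. Being free over $\mathcal O/t^N$, it has the form $\pi_1\otimes\mathcal O/t^N$, where $\pi_1$ is a sum of square integrable representations that does not depend on $N$.

These isomorphisms can be chosen compatibly as $N$ varies, since $GL_k(\mathcal O/t^{N+1})\to GL_k(\mathcal O/t^N)$ is onto. By the choice of $E_1$ and Frobenius reciprocity, $\delta_\nu$ is a quotient of $\rho_1$. So $\delta$ is a summand of $\pi_1$.

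Let $\pi$ be the representation of $M$ induced from $\pi_1$. It is a direct sum of irreducible tempered representations, one of which is $\tau$. By Step 1 and compatibility with induction,
$$\mathcal F_M(\pi_t/t^N)\simeq\widetilde{\mathbb H}_M\otimes_{\mathbb H_M}V/t^N,$$
compatibly with $t$ and with the change of $N$.

*Step 3: conclusion.* For a twisted crossed product by a finite group, induction and coinduction are naturally isomorphic. With (i) and transitivity, this gives
$$\mathcal F_G(I(\pi)/t^N)\simeq\widetilde{\mathbb H}_G\otimes_{\mathbb H_G}\operatorname{ind}(V/t^N),$$
$$\mathcal F_G(\overline I(\pi)/t^N)\simeq\widetilde{\mathbb H}_G\otimes_{\mathbb H_G}\operatorname{coind}(V/t^N).$$
So the maps of **2.4** give compatible $G$-maps between $I(\pi)/t^N$ and $\overline I(\pi)/t^N$, commuting with $t$.

Pass to the limit on the invariants of each compact open subgroup. We obtain $\mathcal O[G]$-linear maps $a:I(\pi)\to\overline I(\pi)$ and $b:\overline I(\pi)\to I(\pi)$, and $ba$ is a scalar of valuation $d(\tau,\nu)$. Lemma **1.2** gives the inequality.

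If $\nu\in a_M^{*+}$, the inequality says that $t^dJ^{-1}$ is regular, by **1.1**. Then $Jv\in t^{d+1}\overline I(\tau)$ implies $v\in tI(\tau)$, so $I^{d+1}=0$. $\square$

&nbsp;

**4.** From now on $G$ is quasi-split, and $\tau$ is an irreducible tempered representation of $M$ with $\psi$-generic cuspidal support. By Rodier's theorem [R] there is a unique irreducible $\psi$-generic representation $\tau^\psi$ with the same cuspidal support. It is tempered by [HM, 2.2] (and [dCHL] in positive characteristic). Of course $\tau^\psi=\tau$ if $\tau$ is $\psi$-generic.

**4.1** By **1.5**, Theorem **3.4** applies with the principal cuspidal datum. Choose $h\in\mathfrak h$. By **2.2**(d) and **3.1**(ii), we may take $\lambda=-h/2$ in (1) and (3).

The roots of $\mathfrak h$ in $\mathfrak n$ are the elements of $\Phi^+-\Phi_M$. Write $\mathfrak n=\bigoplus_j\mathfrak n_j$, where $\mathfrak n_j$ is a simple $\mathfrak{sl}_2$-module of dimension $2e_j+1$ on which $a_M^*$ acts by a linear form $\theta_j$. Each $\theta_j$ is positive on $a_M^{*+}$, and $\theta_j(\xi)\neq0$.

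Put $u_j=\theta_j(\nu+t\xi)$. On $\mathfrak n_j$ the numbers $\beta(x_t)$ are $u_j-e_j,\ u_j-e_j+1,\dots,u_j+e_j$. So (3) and (1) telescope:
$$C_\psi(\nu+t\xi,\tau^\psi)\doteq\prod_j\frac{u_j+e_j}{u_j-e_j-1},\tag{5}$$
$$\mu(\tau_{\nu+t\xi})\doteq C_\psi(\nu+t\xi,\tau^\psi)\,C_\psi(-\nu-t\xi,\tau^\psi).\tag{6}$$

The eigenvalues of $\operatorname{ad}x$ on $\mathfrak n^f$ are the $e_j+\theta_j(\nu)$. Since $\overline{\mathfrak n}$ is dual to $\mathfrak n$, those on $\overline{\mathfrak n}^f$ are the $e_j-\theta_j(\nu)$. Hence
$$d(\tau,\nu)=\#\{j:\ |\theta_j(\nu)|=e_j+1\}.$$
In particular $d(\tau,0)=0$. If $\nu\in a_M^{*+}$, no numerator in (5) vanishes at $t=0$. So *$d(\tau,\nu)$ is then the order of the pole of $C_\psi(\nu+t\xi,\tau^\psi)$ at $t=0$*, for every regular $\xi$.

**4.2 Theorem:** *Let $\nu\in a_M^{*+}$, let $\xi$ be regular, and let $d$ be the order of the pole of $C_\psi(\nu+t\xi,\tau^\psi)$ at $t=0$. Then $d$ is non-negative and independent of $\xi$, and the Jantzen filtration of $i_P^G\tau_\nu$ satisfies $I^{d+1}=0$.*

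*If $\tau$ is $\psi$-generic, then $I^d$ contains the generic constituent of $i_P^G\tau_\nu$. In particular $I^d\neq0$.*

*Proof:* The first part follows from **3.4** and **4.1**.

Let $\tau$ be $\psi$-generic, and put $b=t^dJ^{-1}$. By **3.4**, $b$ maps $\overline I(\tau)$ into $I(\tau)$. Since $Jb=t^d$, the image of $b$ modulo $t$ lies in $I^d$. By (2),
$$\Omega\circ b=t^d\,C_\psi(\nu+t\xi,\tau)\,\overline\Omega,$$
and the right side is non-zero modulo $t$. So $\Omega$ does not vanish on $I^d$, and $I^d$ has a generic irreducible subquotient. By Rodier's theorem, it is the unique generic constituent of $I$. $\square$

This proves **A**. It also shows that if $i_P^G\tau^\psi_\nu$ is irreducible, then $d=0$, and so $i_P^G\tau_\nu$ is irreducible too.

**4.3 Theorem:** *Let $P$ be maximal. Then*
$$s\longmapsto\prod_iL(is,\tau^\psi,r_i)^{-1}\,J_{\overline P|P}(\tau_{s\tilde\alpha})$$
*is holomorphic on $\mathbb C$. If $\tau$ is $\psi$-generic, it vanishes nowhere.*

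*Proof:* For $\Re(s)>0$, the operator and the $L$-functions are regular and non-zero. Twisting $\tau$ by a unitary unramified character, we see that it suffices to treat real points $s\le0$.

For real $s$, let $n(s)$, $\bar n(s)$ and $m(s)$ be the integers of **1.1** for $\nu=s\tilde\alpha$ and $\xi=\tilde\alpha$. Let $c(s)$ be the order of vanishing of $C_\psi(\cdot\,\tilde\alpha,\tau^\psi)$ at $s$, counted negatively at a pole. By **1.4**, for $s\le0$ the number $c(s)$ is the order of the pole of $\prod_iL(is,\tau^\psi,r_i)$. We must therefore show that $n(s)\le c(s)$ for $s\le0$, with equality if $\tau$ is $\psi$-generic.

The adjoint of $J_{\overline P|P}(\tau_{s\tilde\alpha})$ is $J_{P|\overline P}(\tau_{-\bar s\tilde\alpha})$ [W, IV.1]. Hence $\bar n(s)=n(-s)$. By (6), $m(s)=c(s)+c(-s)$. Theorem **3.4** now reads
$$n(s)+n(-s)\le c(s)+c(-s)+d(\tau,s\tilde\alpha).$$
For $s>0$ we have $n(s)=0$, and $d(\tau,s\tilde\alpha)=-c(s)$ by **4.1**. This gives $n(-s)\le c(-s)$. For $s=0$ we have $d(\tau,0)=0$, which gives $n(0)\le c(0)$.

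Finally, let $\tau$ be $\psi$-generic. If $n(s)<c(s)$, the right side of (2) would vanish at $s$. But $\Omega$ is non-zero there. Hence $n(s)=c(s)$. $\square$

&nbsp;
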